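\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{dsfont}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\1}{\mathds{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fS}{\mathfrak{S}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dom}{dom}

\begin{document}

\title[Universal inequalities below the exponent two]{Universal inequalities for the Dirichlet Laplacian below the exponent two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
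The eigenvalue inequalities of Payne--P\'olya--Weinberger, Hile--Protter and Yang all follow from an inequality for Riesz means of the Dirichlet Laplacian that is known for exponents $\gamma\geq 2$. We prove that this inequality remains valid for some $\gamma<2$, in every dimension and on every open set of finite measure. As a consequence, the constant $1+4/d$ in the classical bound on the ratio of consecutive eigenvalues can be lowered by an amount that depends neither on the set nor on the index. We also obtain a version of Yang's inequality with a second term of optimal order.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Universal inequalities and Riesz means}

The subject of this paper is inequalities between eigenvalues of the Laplacian that contain no information about the underlying set other than its dimension. We first recall what is known about them.

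Let $\Omega\subset\R^d$ be a non-empty open set of finite measure and let $0<\lambda_1\leq\lambda_2\leq\ldots$ be the eigenvalues of the Dirichlet Laplacian $-\Delta_\Omega^{\rm D}$, listed with multiplicity. In 1956 Payne, P\'olya and Weinberger \cite{PPW} proved (for $d=2$; see \cite{Thompson} for general $d$) that
\begin{equation}\label{eq: PPW}
	\lambda_{k+1}-\lambda_k\leq\frac4d\,\frac1k\sum_{j=1}^k\lambda_j\,,
	\qquad\text{and hence}\qquad
	\frac{\lambda_{k+1}}{\lambda_k}\leq 1+\frac4d\,.
\end{equation}
They did not expect the constant to be sharp. What is now called the Payne--P\'olya--Weinberger conjecture says that $\lambda_{k+1}/\lambda_k$ never exceeds the ratio of the first two eigenvalues of a ball,
\begin{equation}\label{eq: PPW conjecture}
	\frac{\lambda_{k+1}}{\lambda_k}\leq\frac{j_{d/2,1}^2}{j_{d/2-1,1}^2}\,,
\end{equation}
where $j_{\nu,1}$ is the first positive zero of the Bessel function $J_\nu$. In the plane the two constants are $3$ and $2.538\ldots$. Ashbaugh and Benguria \cite{AB1,AB2} proved \eqref{eq: PPW conjecture} for $k\leq 3$. For larger $k$ the conjecture is open and, as far as we know, no constant smaller than $1+4/d$ has been shown to work for all $k$.

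Inequality \eqref{eq: PPW} was strengthened by Hile and Protter \cite{HP} to
\begin{equation}\label{eq: HP}
	\sum_{j=1}^k\frac{\lambda_j}{\lambda_{k+1}-\lambda_j}\geq\frac d4\,k
\end{equation}
and further by Yang \cite{Yang} (see also \cite{CY}) to
\begin{equation}\label{eq: Yang}
	\sum_{j=1}^k(\lambda_{k+1}-\lambda_j)^2\leq\frac4d\sum_{j=1}^k\lambda_j(\lambda_{k+1}-\lambda_j)\,.
\end{equation}
We refer to \cite{Ashbaugh} for a survey. Neither inequality improves the constant in the second bound in \eqref{eq: PPW}, since both reduce to that bound when $\lambda_1=\ldots=\lambda_k$.

Yang's inequality belongs to a family of inequalities for the Riesz means
\[
	\Tr(-\Delta_\Omega^{\rm D}-\lambda)_-^\gamma=\sum_{k\geq1}(\lambda-\lambda_k)_+^\gamma\,,
\]
where $x_\pm=\max\{\pm x,0\}$. By the work of Harrell and Stubbe \cite{HS1} (see also \cite{AH,HH,LP}), for every $\gamma\geq2$ one has
\begin{equation}\label{eq: HS}
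	\sum_{k\geq1}(\lambda-\lambda_k)_+^\gamma\leq\frac{2\gamma}d\sum_{k\geq1}\lambda_k(\lambda-\lambda_k)_+^{\gamma-1}
	\qquad\text{for all }\lambda\geq0\,.
\end{equation}
Equivalently, the function $\lambda\mapsto\lambda^{-\gamma-d/2}\Tr(-\Delta_\Omega^{\rm D}-\lambda)_-^\gamma$ is non-decreasing. Weyl's law shows that the constant $2\gamma/d$ cannot be lowered. By integration in $\lambda$, as in the argument of Aizenman and Lieb \cite{AL}, inequality \eqref{eq: HS} for one exponent $\gamma>1$ implies it for all larger ones. Thus \eqref{eq: Yang}, which corresponds to $\gamma=2$, is the strongest known member of the family. For $\gamma<2$ the same works give \eqref{eq: HS} only with $4/d$ in place of $2\gamma/d$.

\subsection{Universal inequalities below the exponent two}

The question we address is whether $2$ is the smallest exponent for which \eqref{eq: HS} holds on all sets. Our main result is that it is not.

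\begin{theorem}\label{thm: main}
	Fix $d\geq1$. There is a $\gamma\in(1,2)$ such that for all open sets $\Omega\subset\R^d$ of finite measure and all $\lambda\geq0$,
	\[
		\sum_{k\geq1}(\lambda-\lambda_k)_+^\gamma\leq\frac{2\gamma}d\sum_{k\geq1}\lambda_k(\lambda-\lambda_k)_+^{\gamma-1}\,.
	\]
	Equivalently, $\lambda\mapsto\lambda^{-\gamma-d/2}\Tr(-\Delta_\Omega^{\rm D}-\lambda)_-^\gamma$ is non-decreasing on $(0,\infty)$.
\end{theorem}

\begin{remarks}
	Let us comment on the statement.
	\begin{enumerate}
		\item[(a)] The exponent has to depend on $d$. Taking for $\Omega$ a ball and $\lambda=\lambda_2$, we see that necessarily
		\begin{equation}\label{eq: ball exponent}
			\gamma\geq\frac d2\biggl(\frac{j_{d/2,1}^2}{j_{d/2-1,1}^2}-1\biggr).
		\end{equation}
		The right side equals $1.538\ldots$ for $d=2$ and tends to $2$ as $d\to\infty$.
		\item[(b)] The proof of \eqref{eq: HS} for $\gamma\geq2$ uses commutator identities and the convexity of $E\mapsto(\lambda-E)_+^{\gamma-1}$, and it works equally well with a magnetic field. In that generality the exponent $2$ is optimal. Indeed, for a constant field $B>0$ on a large square in the plane, the eigenvalues are distributed asymptotically with equal weight over the Landau levels $B,3B,5B,\ldots$; see, e.g., \cite{FLW}. At $\lambda=3B$ inequality \eqref{eq: HS} then requires $(2B)^\gamma\leq\gamma B(2B)^{\gamma-1}$, that is, $\gamma\geq2$. For a related threshold in the context of Schr\"odinger operators, see \cite{Stubbe}.
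		\item[(c)] One step of our proof, Lemma \ref{lem: uncertainty}, is a compactness argument. We therefore obtain no numerical value for $\gamma$.
	\end{enumerate}
\end{remarks}

\subsection{Consequences for ratios of eigenvalues}

Theorem \ref{thm: main} lowers the constant $4/d$ in \eqref{eq: PPW} and \eqref{eq: HP}, uniformly in $\Omega$ and $k$.

\begin{corollary}\label{cor: PPW}
	Fix $d\geq1$ and let $\gamma<2$ be as in Theorem \ref{thm: main}. Then for all open sets $\Omega\subset\R^d$ of finite measure and all $k\geq1$,
	\[
		\lambda_{k+1}\leq\Bigl(1+\frac{2\gamma}d\Bigr)\frac1k\sum_{j=1}^k\lambda_j
		\qquad\text{and}\qquad
		\sum_{j=1}^k\frac{\lambda_j}{\lambda_{k+1}-\lambda_j}\geq\frac d{2\gamma}\,k\,.
	\]
	In particular,
	\[
		\sup_{\Omega}\,\sup_{k\geq1}\,\frac{\lambda_{k+1}}{\lambda_k}<1+\frac4d\,.
	\]
\end{corollary}

We stress that we do not prove the conjecture \eqref{eq: PPW conjecture}. It would follow if Theorem \ref{thm: main} held with equality in \eqref{eq: ball exponent}, and we do not know whether this is the case.

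\subsection{A two-term version of Yang's inequality}

Because of Weyl's law, the constant $4/d$ in Yang's inequality itself cannot be lowered uniformly in $k$. Our second theorem identifies the order of the improvement that is possible.

\begin{theorem}\label{thm: two-term}
	Fix $d\geq1$. There is a $c_d>0$ such that for all open sets $\Omega\subset\R^d$ of finite measure and all $k\geq1$,
	\[
		\sum_{j=1}^k(\lambda_{k+1}-\lambda_j)^2\leq\frac4d\bigl(1-c_d\,k^{-\frac1d}\bigr)\sum_{j=1}^k\lambda_j(\lambda_{k+1}-\lambda_j)\,.
	\]
\end{theorem}

The power $k^{-1/d}$ is optimal. Indeed, on a cube the two-term asymptotics for Riesz means of orders $1$ and $2$ (see, e.g., \cite{FL25}) show that the quotient of the two sides of \eqref{eq: Yang} is $1+O(k^{-1/d})$.

There has recently been much progress on bounds that compare the eigenvalues with the measure of $\Omega$; see, for instance, \cite{FLP,Speciel,TW,WX}. The problems considered here are of a different kind. Adding many tiny components to $\Omega$ increases its measure arbitrarily without changing the eigenvalues below a given level, so the measure cannot enter our estimates.

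\subsection{Some comments on the proofs}

Our strategy is taken from the work of Frank and Larson \cite{FL26}. They show that on convex sets the Berezin--Li--Yau and Kr\"oger inequalities, whose classical proofs need $\gamma\geq1$ for reasons of convexity, extend to some $\gamma<1$. Their proof distinguishes two regimes. If the inradius is large compared with the wavelength $\lambda^{-1/2}$, they use uniform semiclassical estimates. Otherwise, they bound a term that the classical proofs discard from below by an \emph{uncertainty principle}, and they use this gain to \emph{extrapolate} in the exponent.

We apply this scheme at the threshold $\gamma=2$ in \eqref{eq: HS}. Two new ingredients are needed.

First, in a general open set both regimes occur at the same time, in different places. We therefore split space according to the size of a capacitary potential of $\R^d\setminus\Omega$. This leads to a quantity $\cB$ that measures how much boundary is seen by the eigenfunctions below $\lambda$. We show in Section \ref{sec: semiclassical} that lowering the exponent from $2$ to $\gamma$ costs at most a constant times $(2-\gamma)\cB$.

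Second, the term discarded in the proof of Yang's inequality does not involve the Fourier transform. It measures the part of the \emph{gradient} of an eigenfunction that lies at high energy with respect to $-\Delta_\Omega^{\rm D}$ itself. The relevant uncertainty principle says that this part cannot be small near the boundary, the reason being that a solution of the Helmholtz equation cannot vanish together with its gradient on a set of positive capacity. In Section \ref{sec: improved} we deduce that the remainder in Yang's inequality is at least a constant times $\cB$. The main results then follow in Section \ref{sec: extrapolation}.

\smallskip

In Sections \ref{sec: prelim}--\ref{sec: improved} we assume that $\Omega$ is bounded with smooth boundary and that $\lambda=1$. Functions on $\Omega$ are extended by zero. We write $a\lesssim b$ if $a\leq Cb$ with a constant $C$ that depends only on $d$. The symbols $\|\cdot\|_p$ denote norms in $L^p(\R^d)$, while $\|\cdot\|$, $\|\cdot\|_{\fS^1}$ and $\|\cdot\|_{\fS^2}$ denote the operator, trace and Hilbert--Schmidt norms.

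\section{Remainder terms and the size of the boundary}\label{sec: prelim}

Let $H:=-\Delta_\Omega^{\rm D}$ and let $\{u_k\}_{k\geq1}$ be an orthonormal basis of real eigenfunctions corresponding to the $\lambda_k$. We set
\[
	\delta_k:=(1-\lambda_k)_+\,,\qquad P:=\1(H\leq2)\,,\qquad \rho:=\sum_{k\geq1}\delta_ku_k^2\,.
\]
Since $P\leq e^2e^{-H}$ and the kernel of $e^{-H}$ is bounded by the free heat kernel,
\begin{equation}\label{eq: density bound}
	\rho\leq\sum_{\lambda_k\leq2}u_k^2\lesssim1\,.
\end{equation}
For $\gamma>1$ and $E\geq0$ let
\[
	y_\gamma(E):=2\gamma E(1-E)_+^{\gamma-1}-d\,(1-E)_+^\gamma\,,\qquad Y_\gamma:=\sum_{k\geq1}y_\gamma(\lambda_k)\,.
\]
Inequality \eqref{eq: HS} at $\lambda=1$ says that $Y_\gamma\geq0$. Since $y_\gamma(|\xi|^2)$ is the divergence of $-\xi(1-|\xi|^2)_+^\gamma$, we have
\begin{equation}\label{eq: zero integral}
	\int_{\R^d}y_\gamma(|\xi|^2)\,d\xi=0\,.
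\end{equation}

\subsection{Sum rules}

We decompose the gradients of the eigenfunctions, componentwise, as
\[
	\nabla u_k=a_k+b_k\,,\qquad a_k:=P\nabla u_k\,,
\]
and we put $p_{jk}:=\int u_j\nabla u_k\,dx\in\R^d$. Note that $p_{jk}=-p_{kj}$. The next lemma is a consequence of the trace identity of Harrell and Stubbe \cite{HS1,HS2}, whose short proof we include.

\begin{lemma}\label{lem: sum rules}
	We have
	\begin{align}
		\sum_{k}\delta_k\|b_k\|_2^2&\leq\tfrac12Y_2\,,\label{eq: tail}\\
		\sum_{j,k}(\delta_j-\delta_k)^2|p_{jk}|^2&\leq Y_3\,,\label{eq: commutator}\\
		\sum_k\delta_k\|(H-\lambda_k)a_k\|_2^2&\leq Y_2+2Y_3\,.\label{eq: almost eigen}
	\end{align}
\end{lemma}

\begin{proof}
	From $(H-\lambda_k)(xu_k)=-2\nabla u_k$ we get $(\lambda_j-\lambda_k)\int xu_ju_k\,dx=-2p_{jk}$. Hence $p_{jk}=0$ if $\lambda_j=\lambda_k$, and such pairs are omitted from the sums below. By Parseval's identity,
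	\[
		\sum_j|p_{jk}|^2=\lambda_k\,,\qquad\sum_j\frac{4|p_{jk}|^2}{\lambda_j-\lambda_k}=-2\int xu_k\cdot\nabla u_k\,dx=d\,.
	\]
	We insert these identities into the definition of $Y_\gamma$ and symmetrize in $j$ and $k$. This is allowed since only finitely many $\delta_k$ are non-zero, and it gives
	\[
		Y_\gamma=\sum_{j,k}|p_{jk}|^2\,T_\gamma(j,k)\,,\qquad T_\gamma(j,k):=\gamma\delta_j^{\gamma-1}+\gamma\delta_k^{\gamma-1}-2\,\frac{\delta_k^\gamma-\delta_j^\gamma}{\lambda_j-\lambda_k}\,.
	\]
	If $\lambda_j,\lambda_k\geq1$, then $T_2=T_3=0$. If $\lambda_j,\lambda_k\leq1$, then $T_2=0$ and $T_3=(\delta_j-\delta_k)^2$. If $\lambda_k<1<\lambda_j$ and $s_j:=\lambda_j-1$, then
	\[
		T_2=\frac{2\delta_ks_j}{\delta_k+s_j}\,,\qquad T_3=3\delta_k^2-\frac{2\delta_k^3}{\delta_k+s_j}\geq\delta_k^2\,.
	\]
	This proves \eqref{eq: commutator}, as well as
	\begin{equation}\label{eq: Y2}
		Y_2=4\sum_{\lambda_k<1<\lambda_j}|p_{jk}|^2\frac{\delta_ks_j}{\delta_k+s_j}\,.
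	\end{equation}
	For $s_j>1$ the quotient in \eqref{eq: Y2} is at least $\delta_k/2$, which gives \eqref{eq: tail}.

	The left side of \eqref{eq: almost eigen} equals $\sum_k\sum_{\lambda_j\leq2}\delta_k(\lambda_j-\lambda_k)^2|p_{jk}|^2$. For $\lambda_j\leq1$ we have $\delta_k(\lambda_j-\lambda_k)^2\leq(\delta_j-\delta_k)^2$. For $0<s_j\leq1$ and $\delta_k>0$ we have
	\[
		\delta_k(\lambda_j-\lambda_k)^2\leq2\delta_k^3+2\delta_ks_j^2\leq2(\delta_j-\delta_k)^2+\frac{4\delta_ks_j}{\delta_k+s_j}\,.
	\]
	Thus \eqref{eq: almost eigen} follows from \eqref{eq: commutator} and \eqref{eq: Y2}.
\end{proof}

\subsection{A capacitary potential}

Let $\theta:=(H+1)^{-1}\1_\Omega$. Functions of this type are a standard tool for describing Dirichlet problems on irregular sets; see, e.g., \cite{BB}. On $\R^d$ we define
\[
	\phi:=1-\theta\,,\qquad v:=e^{\Delta}\phi\,,
\]
where $e^{t\Delta}$ is the heat semigroup of the whole space. By the maximum principle $0\leq\phi\leq1$, and therefore $0<v\leq1$. The function $\phi$ is Lipschitz, equals $1$ outside $\Omega$ and is smooth in $\Omega$ up to the boundary. It satisfies
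\begin{equation}\label{eq: phi}
	(-\Delta+1)\phi=0\ \text{ in }\Omega\,,\qquad(-\Delta+1)\phi\geq0\ \text{ in }\mathcal D'(\R^d)\,.
\end{equation}
One should think of $v(x)$ as the capacity of the part of $\R^d\setminus\Omega$ that lies within a few wavelengths of $x$.

\begin{lemma}\label{lem: potential}
	The following statements hold.
	\begin{enumerate}
		\item[\textup{(i)}] $v\leq e\phi$ and $|\nabla v|+|\Delta v|\lesssim v$.
		\item[\textup{(ii)}] For every $t>0$ there is a $C$, depending only on $d$ and $t$, such that
		\[
			\int_{B_t(x)}\bigl(\phi+|\nabla\phi|^2\bigr)\,dy\leq Cv(x)\qquad\text{for all }x\in\R^d\,.
		\]
		\item[\textup{(iii)}] There are $R\geq1$ and $\eta_0\in(0,1)$, depending only on $d$, such that
		\[
			\int_{B_R(x)}\rho\,dy\geq\frac12\qquad\text{whenever }v(x)\leq\eta_0\,.
		\]
	\end{enumerate}
\end{lemma}

\begin{proof}
	By \eqref{eq: phi}, the function $e^{-t}e^{t\Delta}\phi$ is non-increasing in $t$. Hence $v\leq e\phi$ and $e^{2\Delta}\phi\leq ev$. The first and second derivatives of the heat kernel at time $1$ are bounded by a multiple of the heat kernel at time $2$. This proves (i).

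	The bound on $\int_{B_t(x)}\phi\,dy$ in (ii) is immediate from the definition of $v$. For real $\psi\in C_c^\infty(\R^d)$ we test the equation for $\theta$ with $\psi^2\theta$ and obtain
	\[
		\int\psi^2|\nabla\phi|^2\,dy=\int\psi^2\theta\phi\,dy-\frac12\int(1-\theta^2)\Delta(\psi^2)\,dy\,.
	\]
	Since $0\leq1-\theta^2\leq2\phi$, this gives the bound on the gradient.

	For (iii), choose $R\geq 1$ and a real $\psi\in C_c^\infty(B_R(0))$ with $\|\psi\|_2=1$ and $\|\nabla\psi\|_2\leq\frac12$. Let $f:=\theta\,\psi(\cdot-x)\in H^1_0(\Omega)$. By (ii) we have $1-Cv(x)\leq\|f\|_2^2\leq1$ and $\|\nabla f\|_2\leq\frac12+C\sqrt{v(x)}$. So, if $v(x)$ is small enough,
	\[
		\frac12\leq\|f\|_2^2-\|\nabla f\|_2^2\leq\sum_k\delta_k\Bigl(\int fu_k\,dy\Bigr)^2\leq\int_{B_R(x)}\rho\,dy\,.\qedhere
	\]
\end{proof}

By part (i), the function $\ln v$ is Lipschitz, that is,
\begin{equation}\label{eq: Harnack}
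	v(y)\leq e^{C|x-y|}v(x)\qquad\text{for all }x,y\in\R^d
\end{equation}
with $C$ depending only on $d$. In particular, $v(x)/v(y)\in[\frac34,\frac43]$ if $|x-y|$ is less than some dimensional constant. By Fubini's theorem it follows that for $f\geq0$ and $0\leq s<t\leq\infty$,
\begin{equation}\label{eq: averaging}
	\int_{\{s\leq v\leq t\}}f\,dy\lesssim\int_{\{\frac34s\leq v\leq\frac43t\}}\int_{B_1(x)}f(y)\,dy\,dx\,.
\end{equation}

\subsection{Splitting space into two regimes}

Let $0<\eta\leq\eta_0/4$ be a parameter. It will be fixed in Subsection \ref{sec: proof improved}, and constants implicit in $\lesssim$ do not depend on it. We define
\[
	\cA:=\int_{\{v\leq4\eta\}}v\,dx\,,\qquad\cM:=\int_{\{v\geq\eta\}}\int_{B_R(x)}\rho(y)\,dy\,dx\,,\qquad\cB:=\cA+\cM\,.
\]
These numbers are finite, since $v\to1$ at infinity. The first measures the obstacles of small capacity in the semiclassical region. The second measures the mass of the eigenfunctions in the remaining region. When $\Omega$ is a large ball, $\cB$ is comparable to its surface area.

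Fix a smooth function $Z\colon\R\to[0,1]$ with $Z=1$ on $(-\infty,2]$ and $Z=0$ on $[3,\infty)$, and set
\[
	\zeta:=Z(v/\eta)\,,\qquad g:=\zeta\phi\,,\qquad\chi:=\zeta\theta=\zeta-g\,,\qquad r:=2\nabla\zeta\cdot\nabla\phi+\phi\Delta\zeta\,.
\]
Then $\zeta\in C_c^\infty(\R^d)$, $\chi\in\dom H$ and $0\leq\chi\leq1$. By \eqref{eq: phi},
\begin{equation}\label{eq: Delta g}
	\Delta g=g+r\quad\text{and}\quad\Delta\chi=\Delta\zeta-g-r\qquad\text{in }\Omega\,.
\end{equation}
In what follows $\Delta g$ and $\Delta\chi$ always denote these functions on $\Omega$.

\begin{lemma}\label{lem: cut-offs}
	We have
	\begin{align}
		\int_{\{v\geq2\eta\}}\rho\,dx+\|\nabla\zeta\|_1+\|\Delta\zeta\|_1+\|r\|_1&\lesssim\cM\,,\label{eq: M bounds}\\
		\|g\|_1+\|\nabla g\|_2^2+\|\nabla\chi\|_2^2+\|\Delta\chi\|_2^2&\lesssim\cB\,,\label{eq: B bounds}\\
		\int(1-\chi^2)\rho\,dx+\sum_{\lambda_k\leq2}\int g|\nabla u_k|^2\,dx&\lesssim\cB\,.\label{eq: eigenfunction bounds}
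	\end{align}
\end{lemma}

\begin{proof}
	The bound on the first term in \eqref{eq: M bounds} follows from \eqref{eq: averaging}. By Lemma \ref{lem: potential} (i), the functions $\nabla\zeta$ and $\Delta\zeta$ are bounded by a dimensional constant, and they vanish outside $I:=\{2\eta\leq v\leq3\eta\}$. By \eqref{eq: averaging} and Lemma \ref{lem: potential} (ii) and (iii),
	\[
		\int_I\bigl(1+|\nabla\phi|^2\bigr)\,dx\lesssim\bigl|\{\eta\leq v\leq4\eta\}\bigr|\leq2\cM
		\qquad\text{and}\qquad
		\int_{\{v\leq3\eta\}}\bigl(\phi+|\nabla\phi|^2\bigr)\,dx\lesssim\cA\,.
	\]
	Together with \eqref{eq: Delta g} and $0\leq g\leq1$, these bounds imply \eqref{eq: M bounds} and \eqref{eq: B bounds}.

	For the first term in \eqref{eq: eigenfunction bounds} we use $1-\chi^2\leq2(1-\zeta)+2g$ and \eqref{eq: density bound}. For the second, we test the eigenvalue equation with $gu_k$ and use \eqref{eq: Delta g} to get
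	\[
		\int g|\nabla u_k|^2\,dx=\int\Bigl(\lambda_kg+\frac12(g+r)\Bigr)u_k^2\,dx\,.
	\]
	By \eqref{eq: density bound}, the sum over $\lambda_k\leq2$ is $\lesssim\|g\|_1+\|r\|_1\lesssim\cB$.
\end{proof}

\section{A semiclassical estimate}\label{sec: semiclassical}

In this section we prove that Weyl's law holds in the region selected by $\chi$, with an error of order $\cB$, for test functions that are less regular than $(1-E)_+$.

\begin{proposition}\label{prop: Weyl}
	Let $h\colon[0,\infty)\to\R$ vanish on $[1,\infty)$, be $C^2$ on $[0,1)$ and satisfy
	\begin{equation}\label{eq: symbol}
		|h^{(n)}(E)|\leq(1-E)^{\frac34-n}\qquad\text{for }0\leq E<1\,,\ n=0,1,2\,.
	\end{equation}
	Then
	\[
		\biggl|\sum_kh(\lambda_k)\|\chi u_k\|_2^2-\|\chi\|_2^2\int_{\R^d}h(|\xi|^2)\,\frac{d\xi}{(2\pi)^d}\biggr|\lesssim\cB\,.
	\]
\end{proposition}

We use the localized plane waves $\chi_\xi(x):=(2\pi)^{-d/2}\chi(x)e^{i\xi\cdot x}$, in the spirit of Berezin \cite{Berezin} and Laptev and Safarov \cite{LS}. They belong to $\dom H$ and satisfy
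\begin{equation}\label{eq: plane waves}
	(H-|\xi|^2)\chi_\xi=-(2\pi)^{-d/2}\bigl(2i\xi\cdot\nabla\chi+\Delta\chi\bigr)e^{i\xi\cdot x}\,.
\end{equation}
Define a measure $\mu$ on $[0,\infty)^2$ by
\[
	\int G(E,E')\,d\mu:=\sum_k\int_{\R^d}G(\lambda_k,|\xi|^2)\,|(u_k,\chi_\xi)|^2\,d\xi\,.
\]
By the identities of Plancherel and Parseval, the difference to be estimated in Proposition \ref{prop: Weyl} equals $\int(h(E)-h(E'))\,d\mu$. The main point is the following bound on $\mu$ near $(1,1)$.

\begin{lemma}\label{lem: window}
	For $0<s\leq t\leq1$ we have
	\[
		\int_{\{|E-1|\leq t,\ |E'-1|\leq s\}}(E-E')^2\,d\mu\lesssim t\,s^{\frac12}\,\cB\,.
	\]
\end{lemma}

\begin{proof}
	Let $H_0$ be the operator $-\Delta$ in $L^2(\R^d)$, and put
	\[
		Q:=\1(|H-1|\leq t)\,,\qquad Q_0:=\1(|H_0-1|\leq s)\,,\qquad X:=Q(H\chi-\chi H_0)Q_0\,.
	\]
	The integral in the lemma equals $\|X\|_{\fS^2}^2$, which is at most $\|X\|\,\|X\|_{\fS^1}$. Writing $X=Q(H-1)\chi Q_0-Q\chi(H_0-1)Q_0$ we see that $\|X\|\leq2t$.

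	To bound the trace norm, we use $X=-Q(2\nabla\chi\cdot\nabla+\Delta\chi)Q_0$ and $\nabla\chi=\nabla\zeta-\nabla g$. Integrating by parts in the term that contains $\nabla g$ and using \eqref{eq: Delta g}, we get
	\[
		X=-Q\bigl(2\nabla\zeta\cdot\nabla+\Delta\zeta-g-r+2g\Delta\bigr)Q_0-2\sum_{i=1}^d(\partial_iQ)^*g\,\partial_iQ_0\,.
	\]
	Let $w\in L^1(\R^d)$ and let $D$ be one of the operators $1$, $\partial_i$, $\Delta$. Then
	\[
		\bigl\|Q|w|^{\frac12}\bigr\|_{\fS^2}^2\lesssim\|w\|_1\qquad\text{and}\qquad\bigl\||w|^{\frac12}DQ_0\bigr\|_{\fS^2}^2\lesssim s\,\|w\|_1\,.
	\]
	The first bound follows from $Q\leq P$ and \eqref{eq: density bound}. The second holds because the shell $\{||\xi|^2-1|\leq s\}$ has measure $\lesssim s$. Moreover, $\|g^{1/2}\partial_iQ\|_{\fS^2}^2\lesssim\cB$ by \eqref{eq: eigenfunction bounds}. Each term in $X$ is thus a product of two Hilbert--Schmidt operators, and Lemma \ref{lem: cut-offs} yields $\|X\|_{\fS^1}\lesssim s^{1/2}\cB$.
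\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: Weyl}]
	For $E'\neq1$, which holds $\mu$-almost everywhere, we write
	\[
		h(E)-h(E')=h'(E')(E-E')+\cR(E,E')\,.
	\]
	By \eqref{eq: plane waves} and \eqref{eq: B bounds}, for $|\xi|<1$ we have
	\begin{equation}\label{eq: moments}
	\begin{aligned}
		\sum_k(\lambda_k-|\xi|^2)\,|(u_k,\chi_\xi)|^2&=(2\pi)^{-d}\|\nabla\chi\|_2^2\lesssim\cB\,,\\
		\sum_k(\lambda_k-|\xi|^2)^2\,|(u_k,\chi_\xi)|^2&=\|(H-|\xi|^2)\chi_\xi\|_2^2\lesssim\cB\,.
	\end{aligned}
	\end{equation}
	Since $h'(|\xi|^2)$ is integrable and vanishes for $|\xi|>1$, the term $h'(E')(E-E')$ is $\mu$-integrable and its integral is $\lesssim\cB$ in absolute value. It remains to show that $\int|\cR|\,d\mu\lesssim\cB$. As $\cR$ vanishes when $E,E'\geq1$, there are three regions to consider.

	\smallskip

	{\it Region 1: $E'<1$ and $E>2$.} Here $|\cR|\leq2(E-E')^2(1-E')^{-1/4}$. The bound follows by integrating the second line of \eqref{eq: moments} against $(1-|\xi|^2)_+^{-1/4}$ over $|\xi|<1$.

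	\smallskip

	{\it Region 2: $E<1$ and $E'>2$.} Here $|\cR|=|h(E)|\leq1$. For $\lambda_k<1$ and $|\xi|^2>2$, equation \eqref{eq: plane waves} shows that $|(u_k,\chi_\xi)|$ is bounded by a constant times the sum of the moduli of the Fourier transforms of $u_k\nabla\chi$ and $u_k\Delta\chi$ at $\xi$. By Plancherel's identity, \eqref{eq: density bound} and \eqref{eq: B bounds}, the $\mu$-measure of the region is
	\[
		\lesssim\sum_{\lambda_k<1}\int u_k^2\bigl(|\nabla\chi|^2+|\Delta\chi|^2\bigr)\,dx\lesssim\cB\,.
	\]

	\smallskip

	{\it Region 3: $E,E'\leq2$.} Let $m:=\max\{|1-E|,|1-E'|\}$. We claim that
	\[
		|\cR(E,E')|\lesssim(E-E')^2\,m^{-1}\,|1-E'|^{-\frac14}\,.
	\]
	If $|E-E'|\leq m/2$, then all points between $E$ and $E'$ have distance at least $m/2$ from $1$, and Taylor's formula gives $|\cR|\lesssim(E-E')^2m^{-5/4}$. If $|E-E'|>m/2$, we use $|\cR|\leq2m^{3/4}+|1-E'|^{-1/4}|E-E'|$. In both cases the claim follows from $|1-E'|\leq m$.

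	We now split the region into the sets where $t/2<m\leq t$ and $s/2<|1-E'|\leq s$, with $s\leq t\leq1$ powers of $2$. By Lemma \ref{lem: window}, the integral of $|\cR|$ over Region 3 is
	\[
		\lesssim\sum_{t\leq1}\sum_{s\leq t}t^{-1}s^{-\frac14}\cdot t\,s^{\frac12}\,\cB\lesssim\cB\,.\qedhere
	\]
\end{proof}

We deduce a bound on the cost of lowering the exponent.

\begin{corollary}\label{cor: cost}
	We have $Y_3\lesssim\cB$ and
	\[
		Y_2-Y_\gamma\lesssim(2-\gamma)\,\cB\qquad\text{for all }\tfrac{15}8\leq\gamma<2\,.
	\]
\end{corollary}

\begin{proof}
	Suppose that $h$ satisfies the assumptions of Proposition \ref{prop: Weyl} up to a dimensional factor, that $\int h(|\xi|^2)\,d\xi=0$ and that $h(E)\lesssim(1-E)_+$. Then, by that proposition and \eqref{eq: eigenfunction bounds},
	\[
		\sum_kh(\lambda_k)=\sum_kh(\lambda_k)\|\chi u_k\|_2^2+\sum_kh(\lambda_k)\int(1-\chi^2)u_k^2\,dx\lesssim\cB\,.
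	\]
	By \eqref{eq: zero integral} this applies to $h=y_3$.

	It also applies to $h=(y_2-y_\gamma)/(2-\gamma)$, which is the average over $\beta\in[\gamma,2]$ of
	\[
		\partial_\beta y_\beta(E)=2E\,\delta^{\beta-1}(1+\beta\ln\delta)-d\,\delta^\beta\ln\delta\,,\qquad\delta=1-E\in(0,1]\,.
	\]
	Indeed, since $\beta-1\geq\frac78$, the $n$-th derivative of this function is $\lesssim\delta^{3/4-n}$ in absolute value for $n\leq2$. The first term on the right is non-positive for $\delta\leq1/e$ and at most $2\leq2e\delta$ otherwise. The second term is $\lesssim\delta$. Hence $h(E)\lesssim(1-E)_+$.
\end{proof}

\section{An improved Yang inequality}\label{sec: improved}

The aim of this section is to bound the remainder in Yang's inequality from below by the same quantity $\cB$.

\begin{theorem}\label{thm: improved}
	There is a choice of $\eta\in(0,\eta_0/4]$, depending only on $d$, for which $\cB\lesssim Y_2$.
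\end{theorem}

We treat the two parts $\cM$ and $\cA$ of $\cB$ separately.

\subsection{An uncertainty principle}

The following lemma takes the place of the Amrein--Berthier type inequality used in \cite{FL26}. It says that, where the complement of $\Omega$ has appreciable capacity, the gradient of an eigenfunction cannot be close to a function in the domain of $H$ of moderate graph norm.

\begin{lemma}\label{lem: uncertainty}
	For every $\eta\in(0,1)$ there is an $L>R$ with the following property. For every $\kappa>0$ there is a $K$, depending only on $d$, $\eta$ and $\kappa$, such that
	\[
		\int_{B_R(x)}u^2\,dy\leq K\int_{B_L(x)}|\nabla u-a|^2\,dy+\kappa\int_{B_L(x)}\bigl(u^2+|(H-E)a|^2\bigr)\,dy
	\]
	whenever $\Omega$ is bounded and smooth, $v(x)\geq\eta$, $u$ is a real eigenfunction of $H$ with eigenvalue $E\leq1$, and $a$ is a real vector field with components in $\dom H$. The number $L$ depends only on $d$ and $\eta$.
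\end{lemma}

\begin{proof}
	We write $B_L=B_L(0)$. If $0\leq f\leq1$ on $\R^d$ and $\Delta f=f$ in $B_L$, then the mean value property of this equation gives $f\leq1/m(L/2)$ in $B_{L/2}$, where $m(t)$ is the average of $e^{t\omega_1}$ over the unit sphere. Since $m(t)\to\infty$, we can fix $L>R$ so that
	\begin{equation}\label{eq: choice of L}
		e^\Delta f(0)<\eta\qquad\text{for all such }f\,.
	\end{equation}

	Suppose that the assertion fails for some $\kappa>0$. After translating and normalizing we obtain sets $\Omega_n$, with operators $H_n$ and potentials $\phi_n$ satisfying $e^\Delta\phi_n(0)\geq\eta$, as well as $u_n$, $E_n$, $a_n$ and $F_n:=(H_n-E_n)a_n$, such that
	\[
		\int_{B_R}u_n^2\,dy=1\,,\qquad\int_{B_L}|\nabla u_n-a_n|^2\,dy\to0\,,\qquad\int_{B_L}\bigl(u_n^2+|F_n|^2\bigr)\,dy\leq\frac1\kappa\,.
	\]
	(In this proof the index $n$ refers to the sequence.) Throughout, $\psi$ denotes a real function in $C_c^\infty(B_L)$. For real $w\in\dom H_n$ we have
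	\[
		\int|\nabla(\psi w)|^2\,dy=\int\bigl(\psi^2w\,H_nw+|\nabla\psi|^2w^2\bigr)\,dy\,.
	\]
	This shows first that $u_n$ is bounded in $H^1_{\rm loc}(B_L)$. Then $a_n$ is bounded in $L^2_{\rm loc}(B_L)$, and the same identity shows that it is bounded in $H^1_{\rm loc}(B_L)$. By Lemma \ref{lem: potential} (ii), $\phi_n$ is bounded in $H^1_{\rm loc}(\R^d)$.

	We pass to a subsequence along which $E_n\to E$, $F_n\rightharpoonup F$ in $L^2(B_L)$, and $u_n$, $a_n$, $\phi_n$ converge to $u$, $a$, $\phi$, weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$. Then $\nabla u_n\to a$ in $L^2_{\rm loc}(B_L)$. Hence $u_n\to u$ \emph{strongly} in $H^1_{\rm loc}(B_L)$, $\nabla u=a$ and $u\in H^2_{\rm loc}(B_L)$. Moreover $u\not\equiv0$.

	\smallskip

	\emph{Step 1. The limit $u$ solves the Helmholtz equation in $B_L$.} We test the equation for $u_n$ with $\psi u_n$ and pass to the limit. This gives $u\,(\Delta u+Eu)=0$ almost everywhere. Since $u\in H^2_{\rm loc}$, we also have $\Delta u=0$ almost everywhere on $\{u=0\}$. Thus $\Delta u+Eu=0$ in $B_L$. In particular, $u$ is real analytic and non-zero almost everywhere, and $\Delta a+Ea=0$.

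	\smallskip

	\emph{Step 2. The convergence $a_n\to a$ is strong in $H^1_{\rm loc}(B_L)$.} We argue for each component separately. Testing the equation for $a_n$ with $\psi u_n$, which converges strongly in $H^1$, we find
	\[
		\int F\psi u\,dy=\int\bigl(\nabla a\cdot\nabla(\psi u)-Ea\psi u\bigr)\,dy=0\,.
	\]
	Hence $F=0$. Testing with $\psi a_n$ instead, we now get
	\begin{align*}
		\int\psi|\nabla a_n|^2\,dy&=\int\bigl(\psi F_na_n+E_n\psi a_n^2-a_n\nabla a_n\cdot\nabla\psi\bigr)\,dy\\
		&\to\int\bigl(E\psi a^2-a\nabla a\cdot\nabla\psi\bigr)\,dy=\int\psi|\nabla a|^2\,dy\,,
	\end{align*}
	which proves the claim.

	\smallskip

	\emph{Step 3. The limit $\phi$ satisfies $\Delta\phi=\phi$ in $B_L$.} By \eqref{eq: phi}, $\nu:=(-\Delta+1)\phi$ is a non-negative measure. Let $w_n$ be either $u_n$ or a component of $a_n$, and let $w$ be its limit. Since $\psi w_n\in H^1_0(\Omega_n)$, the equation in \eqref{eq: phi} gives
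	\[
		\int\bigl(\nabla\phi_n\cdot\nabla(\psi w_n)+\phi_n\psi w_n\bigr)\,dy=0\,.
	\]
	By the strong convergence of $w_n$ we may pass to the limit, and we obtain $\int\psi w\,d\nu=0$ for all $\psi$. Therefore the restriction of $\nu$ to $B_L$ is concentrated on
	\[
		S:=\{y\in B_L:\ u(y)=0\,,\ \nabla u(y)=0\}\,.
	\]
	If $d=1$, this set is empty. If $d\geq2$, it is contained in countably many smooth submanifolds of codimension two. This is well known \cite{CF}, and we recall the reason. If $u$ vanishes to exact order $m\geq2$ at a point, then some derivative $\partial^\alpha u$ with $|\alpha|=m-2$ has a non-zero Hessian there. By the equation this Hessian has trace zero, so its rank is at least two. The points of order $m$ lie in $\{\nabla\partial^\alpha u=0\}$, and the implicit function theorem applies.

	Let $S'$ be a compact subset of such a submanifold. Logarithmic cut-offs provide functions $\psi_j\in C_c^\infty(\R^d)$, supported in a fixed ball, with $\psi_j\geq\1_{S'}$ and $\psi_j\to0$ in $H^1$. Then $\nu(S')\leq\int(\nabla\phi\cdot\nabla\psi_j+\phi\psi_j)\,dy\to0$. Hence $\nu=0$ in $B_L$, as claimed.

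	\smallskip

	Since $0\leq\phi\leq1$ and $e^\Delta\phi(0)=\lim_ne^\Delta\phi_n(0)\geq\eta$, Step 3 contradicts \eqref{eq: choice of L}.
\end{proof}

\begin{proposition}\label{prop: M}
	There is a $C_\eta$, depending only on $d$ and $\eta$, and for every $\kappa\in(0,1)$ a $C_{\eta,\kappa}$, depending only on $d$, $\eta$ and $\kappa$, such that
	\[
		\cM\leq C_{\eta,\kappa}Y_2+\kappa\,C_\eta\cB\,.
	\]
\end{proposition}

\begin{proof}
	We apply Lemma \ref{lem: uncertainty} with $u=u_k$ and $a=a_k$, multiply by $\delta_k$, sum over $k$ and integrate over $x\in\{v\geq\eta\}$. By \eqref{eq: Harnack}, the balls $B_L(x)$ are contained in $\{v\geq\eta'\}$ for some $\eta'\in(0,\eta)$ that depends only on $d$ and $\eta$. Using \eqref{eq: tail} and \eqref{eq: almost eigen} we obtain
	\[
		\cM\leq|B_L|\biggl(\frac K2Y_2+\kappa\,(Y_2+2Y_3)+\kappa\int_{\{v\geq\eta'\}}\rho\,dx\biggr).
	\]
	By Corollary \ref{cor: cost}, $Y_3\lesssim\cB$. By \eqref{eq: M bounds} and \eqref{eq: density bound},
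	\[
		\int_{\{v\geq\eta'\}}\rho\,dx\lesssim\cM+\bigl|\{\eta'\leq v\leq2\eta\}\bigr|\leq\cM+\frac\cA{\eta'}\,.
	\]
	Since $L$ and $\eta'$ do not depend on $\kappa$, this proves the proposition.
\end{proof}

\subsection{Obstacles of small capacity}

In the semiclassical region we need a bound that is linear in the capacity, and compactness cannot provide this. Instead we use that near a small obstacle $\nabla u_k$ resembles a multiple of $\nabla\phi$, which lies mostly at high energy.

\begin{proposition}\label{prop: A}
	We have
	\[
		\cA\lesssim\cM+\eta^{\frac12}\cB+(\cB\,Y_2)^{\frac12}\,.
	\]
\end{proposition}

\begin{proof}
	By Lemma \ref{lem: potential} (iii) and \eqref{eq: Harnack},
	\[
		\cA\leq2\int_{\R^d}v(x)\int_{B_R(x)}\rho(y)\,dy\,dx\lesssim\int v\rho\,dx\,.
	\]
	On $\{v\leq2\eta\}$ we have $v\leq e\phi=eg$, and elsewhere $v\leq1$. So, by \eqref{eq: M bounds}, $\cA\lesssim\int g\rho\,dx+\cM$. Since $\rho$ vanishes on $\partial\Omega$, equation \eqref{eq: Delta g} gives
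	\[
		\int g\rho\,dx=-\int\nabla g\cdot\nabla\rho\,dx-\int r\rho\,dx\,.
	\]
	By \eqref{eq: density bound} and \eqref{eq: M bounds}, the last integral is $\lesssim\cM$ in absolute value. Thus it suffices to show that
	\begin{equation}\label{eq: goal A}
		\Bigl|\int\nabla g\cdot\nabla\rho\,dx\Bigr|\lesssim\eta^{\frac12}\cB+(\cB\,Y_2)^{\frac12}\,.
	\end{equation}

	We insert $\nabla u_k=a_k+b_k$ into $\nabla\rho=2\sum_k\delta_ku_k\nabla u_k$. The antisymmetry of $p_{jk}$ yields
	\[
		\nabla\rho=\sum_{\lambda_j,\lambda_k\leq2}(\delta_k-\delta_j)\,p_{jk}\,u_ju_k+2\sum_k\delta_ku_kb_k\,.
	\]
	By the Cauchy--Schwarz inequality, \eqref{eq: density bound}, \eqref{eq: B bounds} and \eqref{eq: tail}, the contribution of the second sum to \eqref{eq: goal A} is at most
	\[
		2\Bigl(\int\rho\,|\nabla g|^2\,dx\Bigr)^{\frac12}\Bigl(\sum_k\delta_k\|b_k\|_2^2\Bigr)^{\frac12}\lesssim(\cB\,Y_2)^{\frac12}\,.
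	\]
	By \eqref{eq: commutator}, the contribution of the first sum is at most $(Y_3J)^{1/2}$, where
	\[
		J:=\sum_{\lambda_j,\lambda_k\leq2}\Bigl|\int u_ju_k\nabla g\,dx\Bigr|^2.
	\]
	Integrating by parts and using Bessel's inequality, we find
	\[
		J\leq4\sum_{\lambda_j,\lambda_k\leq2}\Bigl|\int g\,u_j\nabla u_k\,dx\Bigr|^2\leq4\,\bigl\|Pg^{\frac12}\bigr\|^2\sum_{\lambda_k\leq2}\int g|\nabla u_k|^2\,dx\,.
	\]
	The last sum is $\lesssim\cB$ by \eqref{eq: eigenfunction bounds}. The Schur test with weight $g^{1/2}$ gives
	\[
		\bigl\|Pg^{\frac12}\bigr\|^2\leq e^2\bigl\|g^{\frac12}e^{-H}g^{\frac12}\bigr\|\leq e^2\sup_{\{g>0\}}e^\Delta g\leq e^2\sup_{\{g>0\}}v\leq3e^2\eta\,.
	\]
	Hence $J\lesssim\eta\,\cB$. Since $Y_3\lesssim\cB$ by Corollary \ref{cor: cost}, this proves \eqref{eq: goal A}.
\end{proof}

\subsection{Proof of Theorem \ref{thm: improved}}\label{sec: proof improved}

By Proposition \ref{prop: A} and Young's inequality there is a dimensional constant $C$ such that
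\[
	\cB=\cA+\cM\leq C(\cM+Y_2)+\Bigl(\frac14+C\eta^{\frac12}\Bigr)\cB\,.
\]
We fix $\eta\in(0,\eta_0/4]$ with $C\eta^{1/2}\leq\frac14$. Then $\cB\leq2C(\cM+Y_2)$, and Proposition \ref{prop: M} gives
\[
	\cB\leq2C(C_{\eta,\kappa}+1)\,Y_2+2C\,C_\eta\,\kappa\,\cB\,.
\]
We choose $\kappa$ so that $2CC_\eta\kappa\leq\frac12$. Since $\cB<\infty$, the last term can be absorbed into the left side. \qed

\section{Extrapolation and proofs of the main results}\label{sec: extrapolation}

From now on $\eta$ is fixed as in Theorem \ref{thm: improved}.

An open set of finite measure is the union of an increasing sequence of bounded open sets with smooth boundary. By the variational principle, the $k$-th eigenvalues of these sets decrease to $\lambda_k$. The sums in Theorems \ref{thm: main} and \ref{thm: two-term} involve a bounded number of terms along the sequence, and these terms depend continuously on the eigenvalues. It therefore suffices to prove both theorems for bounded smooth sets.

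\begin{proof}[Proof of Theorem \ref{thm: main}]
	The case $\lambda=0$ is trivial, and by scaling we may assume that $\lambda=1$. By Corollary \ref{cor: cost} and Theorem \ref{thm: improved}, there is a $C$ depending only on $d$ such that
	\[
		Y_\gamma\geq\bigl(1-C(2-\gamma)\bigr)Y_2\qquad\text{for all }\tfrac{15}8\leq\gamma<2\,.
	\]
	Since $Y_2\geq0$ by \eqref{eq: Y2}, we conclude that $Y_\gamma\geq0$ for $\gamma=\max\{\frac{15}8,2-\frac1C\}$. This is the claimed inequality. The equivalence with the monotonicity statement follows from
	\[
		\frac d{d\lambda}\Bigl(\lambda^{-\gamma-\frac d2}\sum_k(\lambda-\lambda_k)_+^\gamma\Bigr)=\lambda^{-\gamma-\frac d2-1}\sum_k\Bigl(\gamma\lambda_k(\lambda-\lambda_k)_+^{\gamma-1}-\frac d2(\lambda-\lambda_k)_+^\gamma\Bigr).\qedhere
	\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: PPW}]
	We use the standard rearrangement argument; compare \cite{Ashbaugh,AH}. Let $c:=2\gamma/d$, $t_j:=\lambda_{k+1}-\lambda_j$ and $t_*:=c\lambda_{k+1}/(1+c)$, so that $c\lambda_j-t_j=(1+c)(t_*-t_j)$. For $\beta\leq\gamma$ and $t_j>0$ we have $(t_j^{\beta-\gamma}-t_*^{\beta-\gamma})(t_*-t_j)\geq0$. Hence, by Theorem \ref{thm: main} with $\lambda=\lambda_{k+1}$,
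	\[
		\sum_{t_j>0}t_j^{\beta-1}(c\lambda_j-t_j)\geq t_*^{\beta-\gamma}\sum_{t_j>0}t_j^{\gamma-1}(c\lambda_j-t_j)\geq0\,.
	\]
	If $\lambda_k<\lambda_{k+1}$, the choices $\beta=1$ and $\beta=0$ give the two inequalities of the corollary. If $\lambda_k=\lambda_{k+1}$, the first inequality follows in the same way, because the terms with $j\leq k$ and $t_j=0$ satisfy $c\lambda_j-t_j>0$. In that case the left side of the second inequality is infinite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: two-term}]
	By scaling we may assume that $\lambda_{k+1}=1$. Let
	\[
		\Sigma:=\sum_{j=1}^k\delta_j=\int\rho\,dx\,.
	\]
	Then $\Sigma\leq k$, and we may assume that $\Sigma>0$. We claim that
	\begin{equation}\label{eq: isoperimetric}
		k^{-\frac1d}\,\Sigma\lesssim\cB\,.
	\end{equation}
	By \eqref{eq: density bound} and \eqref{eq: M bounds}, we have $\Sigma\lesssim|\{v\leq2\eta\}|+\cM$. If $\Sigma\lesssim\cM$, then \eqref{eq: isoperimetric} is clear. Otherwise $\Sigma\lesssim|\{v\leq2\eta\}|$. Since $\zeta=1$ on this set, Sobolev's inequality in $W^{1,1}(\R^d)$ and \eqref{eq: M bounds} give
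	\[
		k^{-\frac1d}\,\Sigma\leq\Sigma^{1-\frac1d}\lesssim\|\zeta\|_{\frac d{d-1}}\lesssim\|\nabla\zeta\|_1\lesssim\cB\,,
	\]
	with the $L^\infty$ norm of $\zeta$ when $d=1$. This proves \eqref{eq: isoperimetric}.

	Combining \eqref{eq: isoperimetric} with Theorem \ref{thm: improved} and using $\lambda_j\leq1$ for $j\leq k$, we find a $c_d>0$ such that
	\[
		4\sum_{j=1}^k\lambda_j\delta_j-d\sum_{j=1}^k\delta_j^2=Y_2\geq4c_d\,k^{-\frac1d}\sum_{j=1}^k\lambda_j\delta_j\,.
	\]
	This is the claimed inequality.
\end{proof}

\end{document}
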